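\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[comma,round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{asmp}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\up}{{\uparrow}}

\title{Majority is not optimal for adaptively secure coin flipping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study collective coin flipping among \(n\) parties, up to \(k\) of whom may be corrupted adaptively.
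Ben-Or and Linial conjectured that majority voting is the optimal protocol, and Lichtenstein, Linial and Saks proved its exact optimality when each party sends one fair bit.
We show that exact optimality fails for general protocols.
For every corruption rate \(k/n\to\varepsilon\in(0,1/2)\), an explicit two-round protocol is more secure than majority by a factor exponential in \(n\).
The second turn is necessary: by a dynamic duality argument adapted from causal distributionally robust optimization, we prove that majority has the best exponent among all single-turn protocols, whatever the length of the messages.
We also show that majority is suboptimal against a single corruption for all large odd \(n\).
Finally, against strongly adaptive adversaries, we match the constant security of majority while tolerating almost \(\sqrt2\) times as many corruptions.
\end{abstract}

\section{Introduction}
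Told that his voting rule could be manipulated, Borda is reported to have answered, \emph{my scheme is intended only for honest men} \citep{black}.
Collective coin flipping asks what can be done without that premise.
In the model of \citet{bl}, \(n\) parties broadcast random messages in order to agree on a random sign.
An adversary watches the execution, takes over up to \(k\) parties at moments of its choice, and speaks for them from then on.
The security of a protocol \(\Pi\) is
\begin{equation}\label{eq-V}
V(\Pi,k)=\min_{\sigma\in\{+,-\}}\ \min_{\text{adversaries}}P(\text{outcome}\neq\sigma),
\end{equation}
the probability that each outcome is guaranteed to keep.
The benchmark is the majority of \(n\) fair votes, whose security we denote by \(M(n,k)\).

The conjecture of Ben-Or and Linial, as recorded in \citet[Conjecture 1.1]{gkp}, asserts that ``majority is the optimal coin-flipping protocol against adaptive adversaries'', and in particular that no protocol keeps constant security beyond \(O(\sqrt n)\) corruptions.
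The latter consequence was proved, up to logarithmic factors, by \citet{hk}.
The exact statement \(V(\Pi,k)\le M(n,k)\), for odd \(n\), was proved by \citet{lls} when each party sends one fair bit.
It has remained open whether longer messages or repeated turns can do better.

We disprove the exact statement.
Our main result, Theorem~\ref{thm-two}, gives a protocol in which each party sends at most two bits and
\[
V(\Pi,k)\ge \exp(ck^4/n^3)\,M(n,k)
\qquad\text{for}\quad Cn^{3/4}(\log n)^{1/4}\le k\le(1/2-\kappa)n,
\]
where \(c,C>0\) depend only on \(\kappa>0\).
The protocol is short to describe: everybody votes, and a narrow victory stands only if enough of the losers concede.
In contrast, Theorem~\ref{thm-single} shows that the best protocol in which nobody speaks twice satisfies
\begin{equation}\label{eq-dual}
\log V(\Pi,k)=\inf_{\lambda\ge0}\{nU(\lambda)-\lambda k\}+O(n^{1/3}),
\qquad U(\lambda)=\lambda-\tfrac12\log(2e^\lambda-1),
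\end{equation}
as does majority.
Thus a second turn improves the exponent, while longer messages do not.
Section~\ref{sec-one} refutes exact optimality also for \(k=1\), where the security is close to \(1/2\).
Section~\ref{sec-strong} treats adversaries who see a message before deciding to corrupt its sender.

The method comes from \citet{jiang}, who computes worst-case expectations over non-anticipative perturbations of a process.
He replaces the perturbation budget by a price \(\lambda\), after which the problem splits into one-step problems that are solved backward in time.
An adaptive attack is a perturbation of this kind.
His theorem does not apply directly, because our budget binds on every path and because we must treat two opposed adversaries together, but the scheme can be adapted and leads to \eqref{eq-dual}.
It also suggests the counterexample.
The minimizer \(\lambda_*\) in \eqref{eq-dual} is what one corruption is worth in a vote, and we design a second round in which a saved corruption is worth strictly less.

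We close with the limits of these results.
They do not contradict the reading of the conjecture in which \(k\) matters only up to a constant factor.
For ordinary adaptive adversaries they leave exact optimality undecided when \(2\le k\lesssim n^{3/4}\), and they do not determine the best exponent over all protocols.

\subsection{Related literature}
Against a static adversary, interaction is known to help greatly: any constant fraction of corruptions below one half can be tolerated, see \citet{feige} and the references there.
Such protocols elect a leader, whom an adaptive adversary simply corrupts.
\citet{dodis} showed that composing them as black boxes does not remove this obstacle.

Work on the adaptive model has concentrated on attacks.
The bound \(\sqrt n\operatorname{polylog}n\) was obtained by \citet{gkp} for symmetric single-turn protocols, by \citet{kkr} for all single-turn protocols, and by \citet{hk} in general.
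For strongly adaptive adversaries, \citet{emm} gave efficient single-turn attacks.
Recently \citet{efron} showed that such an adversary can force any event of probability \(p\) with \(O(\sqrt{n\log(1/p)})\) expected corruptions, for any number of turns.
These results concern orders of magnitude.

The closest work on optimal protocols treats one intervention in a single-turn protocol, also by backward induction.
\citet{kmm} found protocols that improve on majority against a different adversary, who restarts one party after seeing its message.
In our model, \citet{kmw} proved that threshold protocols minimize a potential which approximates the bias within a factor of two, and pointed out that optimal protocols are unknown in most settings.
We know of no earlier protocol that beats the majority of an odd number of parties in this model.
Our constructions use the familiar fact that a rarely sent message is useful to only one of the two adversaries; see \citet[footnote 2]{hk}.

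\subsection{Outline}
Section~\ref{sec-pre} fixes the model and evaluates majority.
Section~\ref{sec-dual} solves the one-step problem with priced corruptions, and Section~\ref{sec-single} iterates it.
The two-round protocol is analyzed in Section~\ref{sec-two}, which also contains a short counterexample with \(n=101\).
Sections~\ref{sec-one} and~\ref{sec-strong} deal with one corruption and with strongly adaptive adversaries.

\section{Preliminaries}\label{sec-pre}
Throughout, \(n=2m+1\ge3\) is odd, logarithms are natural, and \(\Phi\) is the standard normal distribution function.

\subsection{Protocols and adversaries}
\begin{defn}
A \emph{protocol} is a finite rooted tree.
Each internal node \(v\) carries a speaker in \(\{1,\dots,n\}\) and a probability \(p_v\) on its children, and each leaf carries an outcome in \(\{+,-\}\).
Before each message the \emph{adversary}, knowing the path so far, may corrupt parties, at most \(k\) in total.
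If the speaker at \(v\) is corrupted, the adversary chooses the child.
Otherwise the child is drawn from \(p_v\).
The protocol is \emph{single-turn} if no party speaks twice along a path.
\end{defn}

We write \(F_\sigma(\Pi,k)\) for the inner minimum in \eqref{eq-V}.
It is attained by a deterministic adversary.
The quantity \(V\) is the security parameter of \citet[Definition 2.6]{gkp}.

In a round where all honest speakers use the same distribution, we may read their messages successively from one i.i.d.\ sequence, called the \emph{tape}.
Suppose that \(L\) parties each send a bit and that at most \(j\le L\) of them are corrupted.
The first \(L-j\) entries of the tape are then certainly used.
If \(X_i\) is the sum of the first \(i\) entries, it follows that
\begin{equation}\label{eq-tape}
X_{L-j}\le\text{number of ones sent}\le X_{L-j}+j.
\end{equation}
The order of the speakers plays no role here.
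For this reason the results of Sections~\ref{sec-two} and~\ref{sec-one} also hold if the adversary chooses the order within each round.

\subsection{Binomial estimates}
For \(a\ge0\) and \(b>0\), put \(\psi(a,b)=a\log(a/b)-a+b\), so that \(\psi(a,b)\le(a-b)^2/b\).
We use the following bound from \citet[Theorem 11.1.4]{ct}.

\begin{prop}\label{prop-bin}
Let \(0<p<1\) and \(\nu=Lp\). For every integer \(0\le j\le L\),
\[
\frac1{L+1}\le P(\Bin(L,p)=j)\,e^{\psi(j,\nu)+\psi(L-j,L-\nu)}\le1 .
\]
\end{prop}

\subsection{The majority protocol}
By \eqref{eq-tape}, the best attack on majority is to corrupt \(k\) parties at once. Hence
\begin{equation}\label{eq-maj}
M(n,k)=P(\Bin(n-k,1/2)\ge m+1).
\end{equation}

\begin{asmp}\label{asmp}
A constant \(\kappa\in(0,1/2)\) is fixed, and \(1\le k\le(1/2-\kappa)n\).
Implied constants depend only on \(\kappa\).
\end{asmp}

Under this assumption we set
\[
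\varepsilon=\frac kn,\qquad q=1-2\varepsilon,\qquad \rho=\frac1{1+q},\qquad \lambda_*=\log\frac{1+q}{2q}.
\]
The relative entropy of a \(\rho\)-coin with respect to a fair coin is
\begin{equation}\label{eq-D}
D=\rho\log(2\rho)+(1-\rho)\log(2-2\rho)=\rho\log(1/q)-\lambda_* .
\end{equation}
The tail in \eqref{eq-maj} lies between its first term and \(n\) times that term, and \(\rho(n-k)=n/2\).
Proposition~\ref{prop-bin} therefore gives \(\log M(n,k)=-(n-k)D+O(\log n)\).
Since \(2e^{\lambda_*}-1=1/q\), we have \(-(n-k)D=nU(\lambda_*)-\lambda_*k\).
Moreover, \(U'(\lambda)=(e^\lambda-1)/(2e^\lambda-1)\) is increasing and equals \(\varepsilon\) at \(\lambda_*\). Thus
\begin{equation}\label{eq-majdual}
\log M(n,k)=\inf_{\lambda\ge0}\{nU(\lambda)-\lambda k\}+O(\log n),
\end{equation}
and the infimum is attained at \(\lambda_*\).

\section{A one-step duality}\label{sec-dual}
We first consider a single message, and let each adversary choose it at the price of a factor \(e^\lambda\).
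To keep their budgets equal, we require both to do so with the same probability \(h\).
Their continuation values depend on the remaining budget, and hence on \(h\).

Let \(p\) be a probability on a finite set, with elements denoted by \(u\).
For a family \(a=(a_u)\) of functions on \([0,1]\), put
\[
T_ha=(1-h)\sum_up(u)a_u(h)+he^\lambda\min_ua_u(h).
\]

\begin{prop}\label{prop-step}
Let \(\lambda\ge0\) and \(C>0\).
Let \(a_u,b_u:[0,1]\to[0,\infty)\) be continuous, with \(a_u(h)b_u(h)\le C\) for all \(u\) and \(h\).
Then there is \(h\in[0,1]\) such that
\[
T_ha\cdot T_hb\le e^{2U(\lambda)}C .
\]
\end{prop}

\begin{rmk}
The case \(h=0\) of \eqref{eq-kant} below is Kantorovich's inequality.
Equality holds there for a fair choice between two values, which explains the appearance of majority.
\end{rmk}

\begin{proof}
By scaling we may take \(C=1\).
Write \(K=e^\lambda\), so that \(e^{2U(\lambda)}=K^2/(2K-1)\).

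\emph{Step 1.}
The functions \(z_u=(1+a_u)/(1+b_u)\) are continuous and positive.
Since \(a_ub_u\le1\), they satisfy \(a_u\le z_u\) and \(b_u\le1/z_u\).
Let \(\underline z=\min_uz_u\), \(\overline z=\max_uz_u\) and \(r=\overline z/\underline z\).
Expanding \((z_u-\underline z)(\overline z-z_u)\ge0\) gives \(z_u/\underline z+\overline z/z_u\le1+r\). Hence
\[
T_ha/\underline z(h)+\overline z(h)\,T_hb\le(1-h)(1+r(h))+2hK,
\]
and the inequality of arithmetic and geometric means yields
\begin{equation}\label{eq-kant}
T_ha\cdot T_hb\le\frac1{r(h)}\Bigl((1-h)\frac{1+r(h)}2+hK\Bigr)^2 .
\end{equation}

\emph{Step 2.}
If \(r(0)\le2K-1\), take \(h=0\) and note that \((1+r)^2/(4r)\) increases for \(r\ge1\).
If \(r(1)\ge2K-1\), take \(h=1\).
Otherwise, continuity gives \(h\) with \(r(h)=2K-1\).
In each case the right-hand side of \eqref{eq-kant} is at most \(K^2/(2K-1)\).
\end{proof}

\section{Single-turn results}\label{sec-single}
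In this section the message spaces and distributions are arbitrary, and the order of the speakers may depend on the history.

\begin{thm}\label{thm-single}
Let \(\Pi\) be a single-turn protocol.
For every \(\lambda\ge0\) and all integers \(k\ge0\) and \(W\ge8\),
\begin{equation}\label{eq-single}
\sqrt{F_+(\Pi,k)F_-(\Pi,k)}\le2We^{2\lambda W}(1-2/W^2)^{-n}\,e^{nU(\lambda)-\lambda k}.
\end{equation}
Consequently, under Assumption~\ref{asmp},
\[
M(n,k)\le\sup_{\Pi\text{ single-turn}}V(\Pi,k)\le e^{O(n^{1/3})}M(n,k).
\]
\end{thm}

To pass from a price to a budget that binds on every path, we localize in the budget variable.
The cutoff is given by the next lemma, which is proved after the theorem.

\begin{lem}\label{lem-cut}
Let \(W\ge8\) and \(\varphi(x)=\max\{1-x^2/W^2,0\}^2\).
For all real \(x\) and \(h\in[0,1]\),
\[
(1-2/W^2)\varphi(x)\le(1-h)\varphi(x+h)+h\varphi(x+h-1).
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm-single}]
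\emph{Step 1.}
Let \(F_\sigma(v,j)\) be the value of \(F_\sigma\) for the subtree at \(v\) and budget \(j\).
At an internal node, the adversary can leave the speaker honest or, if \(j\ge1\), corrupt it and select any child \(u_0\).
Thus
\begin{equation}\label{eq-rec}
F_\sigma(v,j)\le\sum_up_v(u)F_\sigma(u,j),\qquad F_\sigma(v,j)\le F_\sigma(u_0,j-1).
\end{equation}

\emph{Step 2.}
For real \(y\ge0\), define the continuous function
\[
A_\sigma(v,y)=\sum_{j\ge0}\varphi(j-y)e^{\lambda j}F_\sigma(v,j).
\]
Suppose \(y\ge W\), so that the term \(j=0\) vanishes.
Apply Lemma~\ref{lem-cut} with \(x=j-y\), and use the two bounds in \eqref{eq-rec} on the two resulting terms.
Summing over \(j\) and minimizing over \(u_0\), we obtain, for every \(h\in[0,1]\),
\begin{equation}\label{eq-A}
(1-2/W^2)A_\sigma(v,y)\le(1-h)\sum_up_v(u)A_\sigma(u,y-h)+he^\lambda\min_uA_\sigma(u,y-h).
\end{equation}

\emph{Step 3.}
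We claim that, if the subtree at \(v\) has height at most \(\ell\), then for all \(y\ge0\)
\[
\sqrt{A_+(v,y)A_-(v,y)}\le2We^{2\lambda W}\Bigl(\frac{e^{U(\lambda)}}{1-2/W^2}\Bigr)^{\ell}.
\]
At a leaf one of the two factors is zero.
If \(y<W\), only indices \(0\le j<2W\) contribute, and the claim holds because \(U\ge0\).
In the remaining case, apply Proposition~\ref{prop-step} to \(a_u(h)=A_+(u,y-h)\) and \(b_u(h)=A_-(u,y-h)\).
Together with \eqref{eq-A}, this proves the claim by induction on \(\ell\).

A single-turn protocol has height at most \(n\), and \(A_\sigma(\text{root},k)\ge e^{\lambda k}F_\sigma(\Pi,k)\).
This gives \eqref{eq-single}.
For the last assertion take \(\lambda=\lambda_*\) and \(W=\lceil8n^{1/3}\rceil\), and use \eqref{eq-majdual}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-cut}]
The right-hand side is \(E\varphi(x+\xi)\), where \(\xi\) has mean zero, variance at most \(1/4\), and \(|\xi|\le1\).
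The derivative of \(\varphi\) is Lipschitz, and \(\varphi''\ge-4/W^2\) almost everywhere.
Hence \(E\varphi(x+\xi)\ge\varphi(x)-1/(2W^2)\).
This suffices when \(|x|\le W/\sqrt2\), since then \(\varphi(x)\ge1/4\).
If \(|x|>W/\sqrt2\), then \(|x|-1\ge W/\sqrt3\).
In that case \(\varphi\) is convex on \([x-1,x+1]\), and Jensen's inequality applies.
\end{proof}

\section{Two-turn results}\label{sec-two}
A vote reveals something about the corrupted set, because an adversary who wants \(+\) spends its budget on parties who vote \(+\).
We use this by giving the minority a rare opportunity to concede.
An adversary who leads can force concessions with the corruptions it has saved, but it cannot save many and still lead.
An adversary who trails may have saved more.
It cannot foresee who will concede, however, so its savings are of little use.

We work under Assumption~\ref{asmp}. For an integer \(d\), put
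\[
\gamma_d=(1+q)d,\qquad \mu_d=\frac{\gamma_d}{1-q}.
\]

\begin{defn}[Concession protocol]\label{defn-con}
Fix an integer \(w\ge1\).
In the first round every party broadcasts a fair sign.
Let \(L\le m\) be the size of the minority and \(d=L-(m-w)\).
If \(d\le0\), the outcome is the majority sign.
Otherwise, in a second round, each member of the minority \emph{concedes} with probability \(\mu_d/L\).
The outcome is the majority sign if there are at least \(\mu_d\) concessions, and the minority sign if not.
\end{defn}

We take \(w=\lfloor\theta\varepsilon^2n\rfloor\) with \(0<\theta\le\kappa/8\).
For \(1\le d\le w\) we then have
\begin{equation}\label{eq-par}
1\le\mu_d\le w/\varepsilon\le\kappa n/16,\qquad L-k\ge\kappa n/2 .
\end{equation}
In particular the protocol is well defined.
The implied constants below do not depend on \(\theta\).

\begin{thm}\label{thm-two}
There are \(\theta,c,C>0\), depending only on \(\kappa\), with the following property.
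Under Assumption~\ref{asmp}, if \(k\ge Cn^{3/4}(\log n)^{1/4}\), then the concession protocol \(\Pi\) satisfies
\[
V(\Pi,k)\ge\exp(ck^4/n^3)\,M(n,k).
\]
\end{thm}

\begin{rmk}
By Theorem~\ref{thm-single}, when \(k/n\) tends to a limit in \((0,1/2)\), this protocol is exponentially more secure than every single-turn protocol.
\end{rmk}

The next lemma says that the second round costs less than \(\lambda_*\) for each of the \(\gamma_d\) corruptions it has to absorb.
Its proof follows that of the theorem. Put
\[
\Lambda=\lambda_*-\varepsilon^2/6,\qquad R=w^2/n+\log n.
\]

\begin{lem}\label{lem-tie}
Let \(1\le d\le w\), \(L=m-w+d\) and \(p=\mu_d/L\). Then both
\[
P(\Bin(L,p)\le\mu_d-\gamma_d)\quad\text{and}\quad P(\Bin(L-k,p)\ge\mu_d)
\]
are at least \(\exp(-\gamma_d\Lambda-O(R))\).
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm-two}]
By symmetry we fix a deterministic adversary who wants \(+\), and bound the probability of the outcome \(-\) from below.
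The constant \(C\) is chosen last, so we may assume \(w\ge9\).
We shall use
\begin{equation}\label{eq-DL}
0\le D\le\Lambda .
\end{equation}
To see this, put \(x=2\rho-1=\varepsilon/(1-\varepsilon)\).
Then \(D\le x^2\) and \(\lambda_*=-\log(1-x)\ge x+x^2/2\), so \(\lambda_*-D\ge x/2\ge\varepsilon^2/6\).

\emph{Step 1.}
Let \(N=n-k\) and \(s=\lceil2\sqrt w\rceil\le w-1\).
The first \(N\) entries of the first-round tape are always used.
Let \(\mathcal E\) be the event that exactly \(m-w+s+1\) of them are \(-\).
For \(m-w\le b\le m\),
\[
\frac{P(\Bin(N,1/2)=b)}{P(\Bin(N,1/2)=b+1)}=\frac{b+1}{N-b}=q^{-1}e^{O(w/n)} .
\]
Multiplying \(w-s\) such ratios and using \(P(\Bin(N,1/2)=m+1)\ge M(n,k)/n\), we get
\begin{equation}\label{eq-E}
P(\mathcal E)\ge M(n,k)\,q^{-(w-s)}e^{-O(R)} .
\end{equation}
In Steps 2 and 3 we condition on any values of the first \(N\) entries that belong to \(\mathcal E\).

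\emph{Step 2.}
Let \(N+g\) be the number of honest votes in the first round.
Put \(G=\lceil2\gamma_w\rceil\le4w\) and \(\tau=\min\{g,G\}\).
Let \(\mathcal F_t\) be generated by the entries \(N+1,\dots,N+t\), and let \(b(t)\) count the signs \(-\) among them.
Whether one more entry is read depends only on the earlier entries, so \(\tau\) is a stopping time.

Let \(Q\) be the law under which these entries are independently \(-\) with probability \(\rho\).
By optional stopping, \(E_Q(b(\tau)-\rho\tau)^2\le G/4\le w\).
Hence the event \(\mathcal H=\{|b(\tau)-\rho\tau|\le s\}\) has \(Q(\mathcal H)\ge3/4\).
On \(\mathcal H\), by \eqref{eq-D},
\begin{equation}\label{eq-LR}
\frac{dP}{dQ}\Big|_{\mathcal F_\tau}=e^{\lambda_*\tau}q^{b(\tau)}\ge e^{-D\tau}q^{s}.
\end{equation}

\emph{Step 3.}
We show that on \(\mathcal H\)
\begin{equation}\label{eq-claim}
e^{-D\tau}P(\text{outcome}=-\mid\mathcal F_\tau)\ge\exp\bigl(-\gamma_w(D+\Lambda)-O(R)\bigr).
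\end{equation}
If the conditional probability is one, this follows from \eqref{eq-DL} and \(D\tau\le2\gamma_wD+1\).

Let \(B\) be the total number of votes \(-\), and let \(i\) be the number of them cast by corrupted parties.
On \(\mathcal H\) we have
\begin{equation}\label{eq-B}
B\ge m-w+1+\rho\tau+i .
\end{equation}
If \(\tau=G\), then \(B\ge m+w+1\), and the outcome is certainly \(-\).
So assume \(\tau<G\).
Then \(\tau=g\), and the whole first round is determined by \(\mathcal F_\tau\).

\emph{Case 1: \(B\le m\).}
The minority voted \(-\), and \eqref{eq-B} gives \(d\ge1+\rho g+i\).
Thus \(d\ge1\) and \(g+i<\gamma_d\).
Exactly \(k-g\) votes were cast by corrupted parties, and \(k-g-i\) of these were \(+\).
Hence at most \(g+i\) members of the minority are ever corrupted.
By \eqref{eq-tape}, there are fewer than \(\mu_d\) concessions with probability at least \(P(\Bin(L,p)\le\mu_d-\gamma_d)\).
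Since \(Dg+\gamma_d\Lambda\le\gamma_w(D+\Lambda)\), Lemma~\ref{lem-tie} gives \eqref{eq-claim}.

\emph{Case 2: \(B\ge m+1\).}
The minority voted \(+\), and \(d=m+w+1-B\).
If \(d\le0\), the outcome is certainly \(-\).
Otherwise, by \eqref{eq-tape}, it is \(-\) with probability at least \(P(\Bin(L-k,p)\ge\mu_d)\).
From \eqref{eq-B} we get \(d\le2w-\rho g\), that is, \(g\le2\gamma_w-\gamma_d\).
By \eqref{eq-DL},
\[
Dg+\gamma_d\Lambda\le2\gamma_wD+\gamma_d(\Lambda-D)\le\gamma_w(D+\Lambda),
\]
and Lemma~\ref{lem-tie} again gives \eqref{eq-claim}.

\emph{Step 4.}
By \eqref{eq-D}, \(\gamma_w(D+\Lambda)=w\log(1/q)-\gamma_w\varepsilon^2/6\).
When we combine \eqref{eq-E}, \eqref{eq-LR} and \eqref{eq-claim}, the terms \(w\log(1/q)\) cancel, and
\[
\log\frac{V(\Pi,k)}{M(n,k)}\ge\frac{\varepsilon^2w}6-2s\log\frac1q-O(R)
\ge\frac{\varepsilon^2w}6-C_1\bigl(\varepsilon\sqrt w+\theta\varepsilon^2w+\log n\bigr).
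\]
Here we used \(\log(1/q)=O(\varepsilon)\), and \(C_1\) depends only on \(\kappa\).
Choose \(\theta=\min\{\kappa/8,1/(24C_1)\}\).
Since \(C_1\varepsilon\sqrt w\le\varepsilon^2w/24+6C_1^2\) and \(w\ge\theta\varepsilon^2n/2\), the last expression is at least \(\theta\varepsilon^4n/24-O(\log n)\).
Finally, \(\varepsilon^4n=k^4/n^3\ge C^4\log n\).
The theorem follows with \(c=\theta/48\) and \(C\) large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-tie}]
Write \(\mu=\mu_d\) and \(\gamma=\gamma_d\), so that \(\mu-\gamma=q\mu\).

\emph{Step 1.}
Let \(\ell=(1-q)^{-1}\int_q^1\log x\,dx\). Evaluating the integral gives
\[
\psi(q\mu,\mu)=-\gamma\ell,\qquad\psi(\mu,q\mu)=\gamma(\ell-\log q).
\]
The logarithm lies above its chord on \([q,1]\), and its second derivative there is at most \(-1\). Hence
\[
\frac12\log q\le\ell\le\log\frac{1+q}2-\frac{(1-q)^2}{24}.
\]
It follows that \(-\ell\le\ell-\log q\le\Lambda\).
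Both values of \(\psi\) are therefore at most \(\gamma\Lambda\).

\emph{Step 2.}
For the first probability, apply Proposition~\ref{prop-bin} with \(j=\lfloor q\mu\rfloor\) and \(\nu=\mu\).
Since \(|j-\nu|=O(w)\), \eqref{eq-par} gives \(\psi(L-j,L-\nu)=O(w^2/n)\). Also,
\[
\psi(j,\mu)-\psi(q\mu,\mu)=\int_j^{q\mu}\log\frac\mu a\,da\le1+\log\mu .
\]

\emph{Step 3.}
For the second probability, use \(L-k\) trials, \(j=\lceil\mu\rceil\) and \(\nu=q'\mu\), where \(q'=1-k/L\).
We have \(\kappa\le q'\le q\), \(q-q'=O(\varepsilon w/n)\) and \(1-q'=O(\varepsilon)\).
By \eqref{eq-par}, \(|j-\nu|=O(w)\), so \(\psi(L-k-j,L-k-\nu)=O(w^2/n)\). Finally,
\[
\psi(j,\nu)-\psi(\mu,q\mu)\le\log\frac j\nu+\mu\int_{q'}^q\Bigl(\frac1x-1\Bigr)dx=O(1+w^2/n).\qedhere
\]
\end{proof}

\begin{exam}
Let \(n=101\) and \(k=40\).
The majority sign is the outcome unless the vote is \(51\) to \(50\).
In that case each member of the minority concedes with probability \(p\), where \((1-p)^{10}=0.69\), and the result is reversed if nobody concedes.

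Suppose the adversary wants \(+\), and let \(X\) count the signs \(-\) among the first \(61\) honest votes.
If \(X\ge52\), the adversary fails.
Whenever \(51\) votes are \(-\), it fails with probability at least \(0.31\), since at least ten members of a minority of \(50\) stay honest.
Now let \(X=50\).
If all \(40\) other votes are corrupted and equal \(+\), it fails with probability \(0.69^5>0.155\).
If one of them is a corrupted \(-\) or is honest, it fails with probability at least \(0.31/2=0.155\).
As \(P(X=50)=\frac{51}{11}P(X=51)\), we obtain
\[
V(\Pi,40)-M(101,40)\ge\Bigl(\frac{51}{11}\cdot0.155-0.69\Bigr)P(X=51)>0 .
\]
\end{exam}

\section{The case of one corruption}\label{sec-one}
We now show that the failure of exact optimality is not confined to small probabilities.

\begin{thm}\label{thm-one}
For every sufficiently large odd \(n\), there is a three-round protocol \(\Pi\), in which each party speaks at most twice, such that
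\[
V(\Pi,1)\ge M(n,1)+\tfrac1{40}n^{-3/2}.
\]
\end{thm}

The protocol settles close votes by \emph{rules} of two kinds, indexed by an integer \(t\ge1\).
In rule \(\dn t\), each party who voted \(+\) sends a bit, and the outcome is \(+\) exactly when fewer than \(t\) ones are sent.
In rule \(\up t\), each party who voted \(-\) sends a bit, and the outcome is \(+\) exactly when at least \(t\) ones are sent.
Party \(1\) takes part in neither rule.
An honest bit equals one with probability \(p\), chosen so that the honest probability of \(+\) is a prescribed number \(x\).

There will be \(L=m+O(1)\) participants.
As \(n\to\infty\), \(Lp\) tends to the solution \(\mu\) of \(P(\Poi(\mu)<t)=x\) for rule \(\dn t\), and of \(P(\Poi(\mu)\ge t)=x\) for rule \(\up t\).
We put \(\zeta=P(\Poi(\mu)=t-1)\).

The rules are mixed by a public coin, much as a coin toss is added to the filtration to obtain averages of values in \citet[Section 7]{jiang}.
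The weights are as follows; \(\mu\) and \(\zeta\) are rounded.
\[
\begin{array}{cc|cccc|ccc}
r&x_r&\text{rule}&\text{weight}&\mu&\zeta&d_r\le&u_r\le&H_r\le\\\hline
1&0.369&\dn2&0.52&2.1417&0.25155&0.1309&0.1291&0.561\\
 &     &\up3&0.48&2.1691&0.26884&&&\\
2&0.147&\dn1&0.61&1.9173&0.14700&0.0897&0.0907&0.292\\
 &     &\up3&0.39&1.3178&0.23246&&&\\
3&0.033&\dn1&0.73&3.4112&0.03300&0.0241&0.0232&0.110\\
 &     &\up4&0.27&1.1911&0.08558&&&\\
4&0.004&\dn1&1&5.5215&0.00400&0.0040&0&0.023
\end{array}
\]
Here \(d_r\) and \(u_r\) are the products of the weight and \(\zeta\) for the \(\dn\) rule and the \(\up\) rule of row \(r\).
The number \(H_r\) is the weighted sum of \(\mu\zeta\) over the row.
The table gives
\begin{gather}
u_r+u_{r+1}<x_r-x_{r+1},\qquad d_r+d_{r+1}<x_r-x_{r+1}\qquad(r=1,2,3),\label{eq-t1}\\
u_4<x_4,\qquad u_1+d_1<1-2x_1,\label{eq-t2}\\
\sum_rH_r\le0.986,\qquad\sum_r(2r-1)x_r=1.003.\label{eq-t3}
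\end{gather}

In the first round of \(\Pi\), everybody casts a fair vote.
Let \(a\) be the number of votes \(+\).
If \(a\le m-4\), the outcome is \(-\).
If \(a=m+1-r\) with \(1\le r\le4\), party \(1\) draws a rule from row \(r\), and that rule is played with \(x=x_r\).
If \(a>m\), we do the same with the signs exchanged.
This exchange swaps \(\dn t\) with \(\up t\) and \(x\) with \(1-x\), and preserves \(\mu\) and \(\zeta\).

\begin{proof}[Proof of Theorem~\ref{thm-one}]
By symmetry, let the adversary want \(+\).
Let \(x(a)\) be the honest probability of \(+\) after a first round with \(a\) votes \(+\).
Let \(G(a)\) be the largest increase of this probability that is possible with one corruption, made earlier or later.
Let \(S(a)\) be the largest increase when the corruption has already been spent on a party who voted \(+\).

\emph{Step 1.}
Controlling party \(1\) gains nothing after the vote, because all rules in a row have the same value of \(x\).
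By \eqref{eq-tape}, controlling a participant gains at most
\begin{align*}
(1-p)P(\Bin(L-1,p)=t-1)&=\zeta+o(1)&&\text{in rule }\up t,\\
p\,P(\Bin(L-1,p)=t-1)&=(\mu\zeta+o(1))/m&&\text{in rule }\dn t.
\end{align*}
A party who voted \(+\) takes part only in \(\dn\) rules. Therefore
\[
G(m+1-r)\le u_r+o(1),\quad G(m+r)\le d_r+o(1),\quad\sum_aS(a)\le\frac{\sum_rH_r+o(1)}m,
\]
and \(G\) and \(S\) vanish outside \(m-3\le a\le m+4\).
For large \(n\), it follows that
\begin{equation}\label{eq-nosave}
G(a)+G(a+1)\le x(a+1)-x(a)\qquad\text{for all }a.
\end{equation}
Indeed, for \(m-4\le a\le m+3\) this comes from \eqref{eq-t1} and \eqref{eq-t2}.
For \(a=m+4\) it is the trivial bound \(G(a)\le1-x(a)\).

\emph{Step 2.}
Condition on the first \(n-1\) entries of the first-round tape, and let \(X\) count the signs \(+\) among them.
The remaining vote is a corrupted \(+\), a corrupted \(-\), or honest.
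The adversary then succeeds with probability at most
\[
x(X+1)+S(X+1),\qquad x(X)+G(X),\qquad\tfrac12\bigl(x(X)+G(X)+x(X+1)+G(X+1)\bigr),
\]
respectively.
By \eqref{eq-nosave}, the last two quantities are at most \(x(X+1)\).
Hence \(1-V(\Pi,1)\le E[x(X+1)+S(X+1)]\), whereas \(1-M(n,1)=P(X\ge m)\).

\emph{Step 3.}
For bounded \(z\), we have \(P(X=m+z)=\beta(1-z^2/m+O(m^{-2}))\), where \(\beta=P(X=m)\sim(\pi m)^{-1/2}\). Thus
\begin{align*}
V(\Pi,1)-M(n,1)&\ge\sum_rx_r\bigl(P(X=m+r-1)-P(X=m-r)\bigr)-E\,S(X+1)\\
&\ge\frac\beta m\Bigl(\sum_r(2r-1)x_r-\sum_rH_r-o(1)\Bigr).
\end{align*}
By \eqref{eq-t3}, this is at least \((0.017\sqrt{8/\pi}-o(1))n^{-3/2}\), and \(0.017\sqrt{8/\pi}>1/40\).
\end{proof}

\section{Extension to strongly adaptive adversaries}\label{sec-strong}
A \emph{strongly adaptive} adversary \citep{gkp} sees the message that an honest speaker proposes, and may then corrupt the speaker and replace the message.
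Let \(V^{\mathrm s}\) denote the corresponding security, and let \(k=\lfloor t\sqrt n\rfloor\) with \(t>0\) fixed.
By reversing the first \(k\) unfavorable votes, such an adversary reduces the security of majority to \(\Phi(-2t)+o(1)\).
In this model, repeated turns help already at the scale \(\sqrt n\).

\begin{thm}\label{thm-strong}
For every \(c>\sqrt2\), there are protocols \(\Pi_n\), with a bounded number of one-bit messages per party, such that for every \(t>0\)
\[
\liminf_{n\to\infty}V^{\mathrm s}(\Pi_n,\lfloor t\sqrt n\rfloor)\ge\Phi(-ct).
\]
\end{thm}

\begin{rmk}
The construction replaces each vote by a martingale whose variance is large compared with its range.
Related extremal problems for the range of a martingale are studied in \citet{dgm}.
\end{rmk}

\begin{proof}
\emph{Step 1.}
Fix integers \(\ell,T\ge1\).
One after another, the parties broadcast the steps of a simple random walk from \(0\), one step per round.
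A party stops when the maximum and the minimum of its walk differ by \(\ell\), or after \(T\) steps.
The outcome is \(+\) exactly when the sum of the endpoints is non-negative.

Increasing the range from \(j\) to \(j+1\) takes \(j+1\) steps on average.
By Wald's identity, the variance \(v\) of an honest endpoint therefore tends to \(\ell(\ell+1)/2\) as \(T\to\infty\).
We choose \(\ell\) and \(T\) so that \((\ell+1)/\sqrt v\le c\).

\emph{Step 2.}
Give each party its own tape, and let \(Z_i\) be the honest endpoint determined by tape \(i\).
The \(Z_i\) are i.i.d.\ and centered.
We may assume that a party is corrupted only immediately after proposing a step.
If this happens to party \(i\), let \(Y_i\) be the proposed position; otherwise let \(Y_i=Z_i\).

If the minimum of a corrupted party's walk before the proposal is \(y\), then \(Y_i\ge y-1\), while its actual endpoint is at most \(y+\ell\).
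Hence the actual sum is at most
\[
\sum_iZ_i+\sum_i(Y_i-Z_i)+k(\ell+1).
\]
Given the execution and the proposals, the differences \(Y_i-Z_i\) depend on unread parts of distinct tapes.
They are thus independent, and they are centered by optional stopping.
They are bounded by \(\ell\), and at most \(k\) parties contribute, so their sum has second moment at most \(k\ell^2=o(n)\).
By the central limit theorem, the actual sum is negative with probability at least \(\Phi(-(\ell+1)t/\sqrt v)-o(1)\), uniformly over adversaries.
The same argument applies to the other sign.
\end{proof}

\end{document}
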